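# The upper bound in the Turaev–Viro volume conjecture for fibered 3-manifolds and alternating links

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Chen–Yang conjecture predicts that the Turaev–Viro invariants of a 3-manifold grow exponentially at the rate given by its volume. We prove that they grow no faster than this for every fibered 3-manifold, every alternating link exterior, and every 3-manifold with RFRS fundamental group. The proof replaces saddle-point analysis by an exact recursion between the levels $r$ and $r+2$.

## 1. Introduction

Let $M$ be a compact oriented 3-manifold with empty or toroidal boundary. For odd $r$, let $TV_r(M)$ be its Turaev–Viro invariant at $q=e^{2\pi i/r}$. Put
$$LTV(M)=\limsup_{r\to\infty}\frac{2\pi}{r}\log TV_r(M),\qquad \mathrm{Vol}(M)=v_3\|M\|,$$
where $\|M\|$ is the Gromov norm and $v_3$ is the volume of the regular ideal tetrahedron. The volume conjecture of Chen and Yang [CY], as extended by Detcherry and Kalfagianni [DK], says that $LTV(M)=\mathrm{Vol}(M)$.

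**Previous results.** Detcherry and Kalfagianni proved $LTV(M)\le C\|M\|$ with $C\approx 8.4\cdot10^9$, and $LTV\le10.5\,\mathrm{Vol}$ for highly twisted links. The sharp estimate for a single $6j$-symbol [BDKY] improves these constants, but term-by-term estimates ignore cancellation in the state sum.

To my knowledge, the inequality $LTV\le\mathrm{Vol}$ was known for hyperbolic manifolds only in special families with tractable state sums. Examples are:

- the figure-eight knot and the Borromean rings [DKY];
- surgeries on the figure-eight knot [O, WY];
- fundamental shadow links and related families [BDKY, Be];
- certain fillings of fundamental shadow links [S, MWYY].

See [KMW] for recent results and further references.

**Theorem A.** *The inequality $LTV(M)\le \mathrm{Vol}(M)$ holds in each of the following cases.*

*(a) $M$ fibers over the circle, with or without boundary.*

*(b) $M$ is the exterior of a link in $S^3$ that has a connected Seifert surface with handlebody complement and nonsingular Seifert matrix.*

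*(c) $\pi_1M$ is RFRS in the sense of Agol [A].*

The inequality passes from components, prime summands and JSJ pieces to the whole manifold [DK]. Seifert's algorithm on a connected homogeneous diagram gives a surface as in (b) [Cr]. So the theorem covers **all alternating links and all positive links**. By [DKY], their colored Jones polynomials therefore satisfy
$$\limsup_{m\to\infty}\frac{2\pi}{m}\log\max_{1\le \mathbf i\le m}\left|J_{L,\mathbf i}\left(e^{2\pi i/(m+1/2)}\right)\right|\le \mathrm{Vol}(S^3\setminus L).$$

Let $f$ be an orientation-preserving homeomorphism of a compact connected surface $\Sigma$, with mapping torus $M_f$. For each $f$-invariant coloring $c$ of $\partial\Sigma$, it acts on the $SO(3)$ TQFT space $V_r(\Sigma,c)$ with Kauffman variable $e^{i\pi/r}$ [BHMV]. Let $s_r(f)$ be the largest spectral radius of these actions.

**Theorem B.** $\displaystyle\limsup_{r\to\infty}\frac{4\pi}{r}\log s_r(f)\le\mathrm{Vol}(M_f)$.

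Recall from [DK] that $TV_r(M)=\|RT_r(M)\|^2$, where the Reshetikhin–Turaev vector $RT_r(M)$ lies in a Hilbert space with an orthonormal basis of colored solid tori. Thus $TV_r(M_f)=\sum_c|\mathrm{tr}(f\mid V_r(\Sigma,c))|^2$. Dimensions grow polynomially, so Theorem B implies Theorem A(a). The figure-eight knot gives equality in both theorems.

I do not prove the lower bound in the conjecture. The upper bound also remains open in general, for example for hyperbolic rational homology spheres.

**Method.** Section 2 proves the recursion, and Section 3 combines it with a maximum principle. Section 4 treats surfaces with boundary. Section 5 reduces everything else to that case by adapting Agol's virtual fibering argument.

The recursion is modeled on the Connes–Rieffel bimodules between quantum tori and on the factorization of quantum dilogarithms at rational parameters [GK]. Section 4 uses ideas of Bonahon–Wong [BW] and Fock–Goncharov [FG2].

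## 2. A recursion in the level

Let $r\ge7$ be odd, and put
$$N=\frac r2,\quad \rho=\frac N{N+1},\quad \mathbf e(s)=e^{2\pi is},\quad \zeta^s=\mathbf e(s/N),\quad \sigma=-\zeta^{1/4}.$$
Then $\zeta$ and $\sigma$ are primitive $r$-th roots of unity, and $\sigma^4=\zeta$. Let $D$ be the Bloch–Wigner function, so $D(z)$ is the signed volume of an ideal tetrahedron of shape $z$.

A *family* is a sequence of functions $F_r:(\mathbb Z/r)^d\to\mathbb C$, viewed as periodic functions on $\mathbb Z^d$. It may depend on a parameter in a compact set. All bounds and limits are then uniform in the parameter, and limits do not depend on it.

Let $X_iF(k)=\zeta^{k_i}F(k)$ and $Y_iF(k)=F(k+e_i)$. A *difference operator* is a sequence $\sum a_{pq}(r)X^pY^q$ with fixed finite support and convergent coefficients. Its *symbol* is $\sum a_{pq}(\infty)x^py^q$. Let $\mathrm{Ch}(F)\subset(\mathbb C^*)^{2d}$ be the common zero set of the symbols of all difference operators annihilating $F$.

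Let $\mathcal E$ be the space of entire functions on $\mathbb C^d$ for which all the seminorms $\sup_{|\mathrm{Im}\,z|\le B}e^{B|z|}|c(z)|$ are finite. Partial Fourier transforms and multiplication by $\mathbf e(\text{real quadratic form})$ act continuously on it.

**Definition.** A family is *recursive* if
$$F_{r+2}(k')=\sum_{k\in\mathbb Z^d}c_r(k-\rho k')F_r(k),\tag{1}$$
where $c_r$ is bounded in $\mathcal E$ and converges locally uniformly to some $c$. Its *rate* is
$$\lambda(x,y)=\log\Big|\sum_{j\in\mathbb Z^d}c(u+j)y^j\Big|+\mathrm{Re}\,u\cdot\log|y|,\qquad x=\mathbf e(u).\tag{2}$$

The rate does not depend on the choice of $u$. Iterating (1) gives the a priori bound $|F_r|\le e^{CN}$.

**Lemma 1.** *Tensor products of recursive families are recursive, and their rates add. The following operations and their inverses also preserve recursive families:*

- *a change of variables in $GL_d(\mathbb Z)$;*
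- *multiplication by $\zeta^{k_ik_j}$ with $i\ne j$, or by $\gamma(k_i)=\sigma^{k_i}\zeta^{k_i(k_i-1)/2}$;*
- *the Fourier transform $F\mapsto r^{-1/2}\sum_k\zeta^{-kl}F(k)$ in one variable.*

*Each induces a transformation of $(\mathbb C^*)^{2d}$ carrying $\mathrm{Ch}$ and $\lambda$ to those of the new family.*

*Proof.* Tensor products and changes of variables are immediate. For $z=k-\rho k'$ we have
$$\frac{z_i}N=\frac{k_i}N-\frac{k_i'}{N+1},\qquad \frac{z_iz_j}\rho=(k_i-k_i')(k_j-k_j')+\frac{k_ik_j}N-\frac{k_i'k_j'}{N+1}.\tag{3}$$
This gives the first two rows of the table. Poisson summation gives the third, where $\hat c(\xi)=\int c(t)\mathbf e(-t\xi)\,dt$ and $y=\mathbf e(v)$.

| Operation | New kernel | Transformation | Factor multiplying the sum in (2) |
|---|---|---|---|
| $\zeta^{k_ik_j}$ | $\mathbf e(-z_iz_j/\rho)\,c_r$ | $(y_i,y_j)\mapsto(x_jy_i,x_iy_j)$ | $\mathbf e(-u_iu_j)$ |
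| $\gamma(k_i)$ | $\mathbf e\big(-\frac{z_i^2}{2\rho}+\frac{z_i}{4N}\big)c_r$ | $y_i\mapsto-x_iy_i$ | $\mathbf e(-u_i^2/2)$ |
| Fourier | $\rho^{-1/2}\hat c_r(-z/\rho)$ | $(x,y)\mapsto(y,1/x)$ | $\mathbf e(uv)$ |

Conjugating the operators $X_i,Y_i$ shows that $\mathrm{Ch}$ transforms as stated. In each row, the modulus of the last factor cancels the change in $\mathrm{Re}\,u\cdot\log|y|$. ∎

Put $E(w)=\pi^{-1/2}\int_w^\infty e^{-t^2}dt$. The constant family $1$ is recursive, with kernel $E(z)-E(z+1)$ and rate $0$ on $\{y=1\}$.

For $\mathbf e(2\alpha)+\mathbf e(2\beta)=1$, define the *cyclic dilogarithm* $\psi$ by
$$\psi(0)=1,\qquad \psi(k+1)=\zeta^{-\beta}(1-\zeta^{k+\alpha})\psi(k).$$
It is $r$-periodic and nowhere zero. The parameter $(\alpha,\beta)$ does not depend on $r$.

**Proposition 2.** *For $\epsilon=\pm1$, the family $\psi^\epsilon$ is recursive. On the curve $y=(1-x)^\epsilon$, which contains $\mathrm{Ch}(\psi^\epsilon)$, its rate is $-\epsilon D(x)/2\pi$.*

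*Proof.* We use Faddeev's quantum dilogarithm in the form $G(w)=G_b(w/b)$, with $b=\sqrt\rho$ [PT]. It depends continuously on $\rho$, has no zeros or poles in $0<\mathrm{Re}\,w<1+\rho$, and satisfies
$$G(w+1)=(1-\mathbf e(w/\rho))G(w),\qquad G(w+\rho)=(1-\mathbf e(w))G(w),$$
$$G(w)G(1+\rho-w)=e^{\pi iw(w-1-\rho)/\rho}.$$
At $\rho=1$, its closed form [GK] gives
$$\log|G(u+1)|=\mathrm{Re}\,u\,\log|1-x|+D(x)/2\pi,\qquad x=\mathbf e(u).\tag{4}$$

We first construct an entire partition of unity divisible by $G$. Put
$$h(w)=\prod_{l\ge1}\big(1-e^{-(w-l\rho)^2}\big),\quad H(w)=E(w)\prod_{j\ge1}h(w-j),\quad \chi(w)=H(w)-H(w+1).$$
Work in a fixed horizontal strip, with constants independent of $r$. There $h$ is bounded, and so is $h(w)/(1-\mathbf e(w/\rho))$ for $\mathrm{Re}\,w\ge1/2$.

If $n+\frac12\le\mathrm{Re}\,w\le n+\frac32$ with $n\ge0$, then
$$G(w)=G(w-n)\prod_{j=1}^n\big(1-\mathbf e((w-j)/\rho)\big),$$
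so $|H/G|\le C^{n+1}|E|$. For $\mathrm{Re}\,w\le1/2$, the functional equation gives $|1/G|\le C^{1+|w|}$, while $H-1$ has Gaussian decay. Hence $\chi/G$ is bounded in $\mathcal E$. By telescoping, $\sum_j\chi(w+j)=1$.

Put $w_0=\rho+\alpha/(N+1)$ and $z=k-\rho k'$. Since $2\alpha\notin\mathbb Z$, the point $z+w_0$ is not a zero or pole of $G$. The functional equations and (3) give
$$\frac{\psi_r(k)}{\psi_{r+2}(k')}=\zeta^{-\beta z}\,\frac{G(z+w_0)}{G(w_0)}.$$
Indeed, both sides equal $1$ at $k=k'=0$, and they change by the same factor when $k$ or $k'$ increases by one. Thus (1) holds with
$$c_r(z)=G(w_0)\,\zeta^{\beta z}\,(\chi/G)(z+w_0).$$

In the limit $\rho=w_0=1$. For $y=1-x$ we have $G(u+1+j)=y^jG(u+1)$, so the sum in (2) is $G(1)/G(u+1)$. Now (4) gives the rate.

For $\epsilon=-1$, use the partition of unity $\chi(1+\rho-w)$ instead. Its product with $G(w)$ is bounded in $\mathcal E$ by the reflection formula, and the same computation applies. ∎

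## 3. Growth estimates

Let $F$ be recursive and let $\Phi\ge0$ be smooth on $\mathbb R^d$. For bounded $S\subset\mathbb R^d$ put
$$\mathcal M_r(S)=\max_{k\in\mathbb Z^d\cap NS}|F_r(k)|e^{-N\Phi(k/N)}.$$

**Lemma 3 (maximum principle).** *Let $K$ be compact and $U$ a bounded neighborhood of $K$. Suppose that $\lambda<v$ at every point $(\mathbf e(u),y)\in\mathrm{Ch}(F)$ with $u\in K$ and $\log|y|=\nabla\Phi(u)$. Then for each sufficiently large integer $b$, and all $r$ large in terms of $b$,*
$$\mathcal M_{r+2b}(K)\le e^{bv}\max(\mathcal M_r(U),1).$$

*Proof.* Let $\mathcal B$ be the commutative Banach algebra of continuous maps $K\to\ell^1(\mathbb Z^d)$, written $\sum_ja_j(u)t^j$. Let $I$ be the closed ideal generated by the elements $P(\mathbf e(u),e^{\nabla\Phi(u)}t)$, where $P$ is the symbol of an annihilator of $F$. Put
$$\Theta=\sum_jc(u+j)e^{\nabla\Phi(u)\cdot(u+j)}t^j.$$
The characters of $\mathcal B/I$ are evaluations at the points in the hypothesis, where $|\Theta|=e^\lambda$. By the spectral radius formula, $\|\Theta^b\|_{\mathcal B/I}<e^{bv}$ for all large $b$.

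Fix such a $b$, and suppose the conclusion fails along a sequence of levels. Let $k_r$ attain $\mathcal M_{r+2b}(K)$. We may assume $k_r/N\to u\in K$. Put $\xi=\nabla\Phi(u)$ and
$$h_r(j)=\frac{F_r(k_r+j)e^{-N\Phi(k_r/N)}}{\max(\mathcal M_r(U),1)}.$$
Then $|h_r(j)|\le e^{C|j|}$. For $k_r+j\in NU$ this holds because $\Phi$ is Lipschitz on $U$. Otherwise $|j|$ is at least a constant times $N$, and the a priori bound applies.

Pass to a pointwise limit $h$. It satisfies $|h(j)|\le e^{\xi\cdot j}$ and the limiting difference equations. So the functional
$$\mathcal L\Big(\sum a_jt^j\Big)=\sum a_j(u)e^{-\xi\cdot j}h(j)$$
has norm at most $1$ and vanishes on $I$.

Apply (1) $b$ times, noting that $k-\rho k'=(k-k')+k'/(N+1)$. Also
$$(N+b)\Phi\big(k_r/(N+b)\big)-N\Phi(k_r/N)\to b(\Phi(u)-u\cdot\xi).$$
Dominated convergence gives
$$\frac{\mathcal M_{r+2b}(K)}{\max(\mathcal M_r(U),1)}\to e^{-b\Phi(u)}|\mathcal L(\Theta^b)|<e^{bv},$$
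a contradiction. ∎

Now take variables $(k,l)\in(\mathbb Z/r)^n\times(\mathbb Z/r)^n$. A *monomial* is an operator $W=\sigma^eX^pY^q$ acting on $k$, with fixed integer data and $(p,q)\ne0$. Since $W^r=1$, we can let $\psi(W)$ act by $\psi(j)$ on the $\zeta^j$-eigenspace.

Given monomials $W_1,\dots,W_m$, cyclic dilogarithms $\psi_j$ and signs $\epsilon_j$, put
$$F=\psi_1(W_1)^{\epsilon_1}\cdots\psi_m(W_m)^{\epsilon_m}\,\zeta^{k\cdot l}.$$
Write $W_iW_j=\zeta^{c_{ij}}W_jW_i$, and let $w_j$ be the symbol of $W_j$. Define rational functions on $(\mathbb C^*)^{2n}$ by
$$z_j=w_j\prod_{i<j}(1-z_i)^{\epsilon_ic_{ij}}.$$
Each $z_j$ is nonconstant, since it is the image of $w_j$ under a composition of field automorphisms of the form $w\mapsto w(1-w_i)^{\epsilon_i c(W_i,W)}$. Let
$$V=\sup\Big|\sum_j\epsilon_jD(z_j)\Big|,$$
taken over the points where no $z_j$ equals $1$.

**Theorem 4.** *Restrict $r$ to one class modulo $4$. Suppose that the projection of $\mathrm{Ch}(F)\subset(\mathbb C^*)^{4n}$ to the $2n$ coordinates belonging to $k$ has finite fibers. Then there is a Laurent polynomial $\Pi\ne0$ such that, for each compact $K\subset\mathbb R^{2n}$ on which $\Pi(\mathbf e(u))$ does not vanish,*
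$$\limsup_r\frac1N\log\max_{(k,l)\in NK}|F_r(k,l)|\le\frac V{2\pi}.$$

*Proof.* **Step 1: a recursive deformation.** For $\mu\in\mathbb Z^m$ put
$$F_\mu=\prod_j\psi_j(\zeta^{\epsilon_j\mu_j}W_j)^{\epsilon_j}\,\zeta^{k\cdot l}.$$
Define $\tilde F(k,l,\kappa)$ by the same formula, with $\kappa$ in place of $\mu$ and each $W_j$ replaced by $\tilde W_j=\sigma^{p\cdot q}X^pY^q$. We have $\sigma=\zeta^s$, where $s$ is whichever of $(r+1)/4$ and $(3r+1)/4$ is an integer. So $F_\mu=\tilde F(\cdot,\cdot,\kappa^0+\mu)$, where $\kappa^0=Nt^0+O(1)$ for a fixed $t^0\in\mathbb R^m$.

The family $\tilde F$, taken over all odd $r$, is recursive. To see this, write $\psi(\epsilon\kappa)^\epsilon=\sum_sa(s)\zeta^{s\kappa}$. Then
$$\psi(\zeta^{\epsilon\kappa}\tilde W)^\epsilon=\sum_sa(s)\zeta^{s\kappa}\tilde W^{\epsilon s},\qquad (\tilde W^sh)(k)=\gamma(s)^{p\cdot q}\zeta^{sp\cdot k}h(k+sq).$$
Applying one factor therefore amounts to tensoring with $\psi(\epsilon\kappa)^\epsilon$ and then performing operations from Lemma 1. The composite of these operations commutes with the shifts in all the $\kappa_j$. Let $T_j$ be the symbol of the shift in $\kappa_j$. By Proposition 2,
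$$\lambda=-\frac1{2\pi}\sum_j\epsilon_jD(1-T_j)\quad\text{on }\mathrm{Ch}(\tilde F).\tag{5}$$

Put $\mathbf n_j=\sum_{i<j}\epsilon_ic_{ij}e_i$. Use the recurrence for $\psi_j$ and move $W_j$ to the left. This gives
$$F_{\mu+e_j}=\zeta^{-\beta_j}\big(F_\mu-\zeta^{\alpha_j'+\epsilon_j\mu_j}W_jF_{\mu+\mathbf n_j}\big),\tag{6}$$
where $\alpha_j'$ is $\alpha_j$ or $\alpha_j-1$. Hence the points of $\mathrm{Ch}(\tilde F)$ with $\kappa$-position $\mathbf e(t)$ satisfy
$$T_j=1-\mathbf e\big(\epsilon_j(t_j-t_j^0)\big)\,w_jT^{\mathbf n_j}.\tag{7}$$
At $t=t^0$ this says $T_j=1-z_j$.

**Step 2: a cone of controlled deformations.** Define a basis of $\mathbb Z^m$ inductively by $\omega_j=e_j+C_j(\omega_1+\dots+\omega_{j-1})$. Choose the integer $C_j\ge0$ so large that $\omega_j-e_j+\mathbf n_j$ is a nonnegative combination of $\omega_1,\dots,\omega_{j-1}$. Induction using (6) gives
$$F_{\mu+\omega_j}=P_j(\mu)F_\mu.\tag{8}$$
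Here $P_j(\mu)$ is a fixed trigonometric polynomial in $\mu/N$ whose coefficients are difference operators in $k$. The symbol of $P_j(0)$ is $(1-z)^{\omega_j}$, in multi-index notation.

Put $\omega=\sum\omega_j$. Then $\Delta=(1-z)^\omega$ is a nonzero Laurent polynomial. By hypothesis, $\mathrm{Ch}(F)\cap\{\Delta=0\}$ has dimension less than $2n$. Choose $\Pi\neq0$ vanishing on its projection to the $2n$ coordinates $x$.

Fix $u_0$ with $\Pi(\mathbf e(u_0))\ne0$. It suffices to prove the bound near $u_0$. Choose a closed ball $B\subset(\mathbb R/2\mathbb Z)^{2n}$ about $u_0$ on which $\Pi\circ\mathbf e$ has no zero. Choose a smooth function $\Phi_0\ge0$ on this torus that vanishes near $u_0$, and put $f_\mu=e^{-N\Phi_0(\cdot/N)}F_\mu$. By the a priori bound, we can take $\Phi_0$ so large outside $B$ that $|f_0|\le e^{-N}$ there.

Conjugating a difference operator by this weight gives a finite sum $\sum_qa_{q,r}(\cdot/N)Y^q$ with coefficients converging in $C^1$. Its symbol is $P(\mathbf e(u),e^{\nabla\Phi_0(u)}y)$, viewed on the compact set $|y|=1$. Such sums are uniformly bounded on $\ell^2$, are closed under products and adjoints, and commute up to $O(1/N)$. In particular, (8) gives
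$$\|f_{\sum\nu_j\omega_j}\|\le C^{\sum\nu_j}\|f_0\|\qquad(\nu_j\ge0).\tag{9}$$

**Step 3: a lower bound inside the cone.** We claim that there are $\eta,\delta_0>0$ such that, for large $r$,
$$\|f_0\|\ge1\quad\Longrightarrow\quad\|f_{s\omega}\|\ge\eta^s\|f_0\|\quad\text{for }0\le s\le\delta_0N.\tag{10}$$
By (8), $f_{(s+1)\omega}=\Delta_sf_{s\omega}$, where $\Delta_0$ is the weighted operator with symbol $\Delta$. Both $\Delta_{s+1}-\Delta_s$ and $[\Delta_s,\Delta_s^*]$ are $O(1/N)$.

Take finitely many annihilators whose symbols cut out $\mathrm{Ch}(F)$, and let $Q_i$ be their weighted versions. Let $a(u)\ge0$ be smooth with zero set $B$. Then
$$\Delta_0^*\Delta_0+\sum Q_i^*Q_i+a^2$$
has a strictly positive symbol. It is therefore bounded below by a positive constant for large $r$: subtract a small constant from the symbol, and approximate the square root of the rest by a finite Fourier sum in $y$. Since $Q_if_0=0$ and $\|af_0\|\to0$, we get $\|f_\omega\|\ge2\eta\|f_0\|$ for some $\eta>0$.

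Put $\varrho_s=\|f_{(s+1)\omega}\|/\|f_{s\omega}\|$ and $g=f_{(s+1)\omega}$. Cauchy–Schwarz gives $\varrho_s\|g\|\le\|\Delta_s^*g\|$. Also $\|\Delta_s^*g\|^2\le\|\Delta_{s+1}g\|^2+C\|g\|^2/N$. Hence $\varrho_{s+1}^2\ge\varrho_s^2-C/N$, which proves (10).

**Step 4: conclusion.** Write $t=t^0+\sum s_j\omega_j$. We apply Lemma 3 to $\tilde F$ with
$$\Phi=\Phi_0(u)+\frac L\delta\sum_j(s_j-3\delta)^2,$$
$$K'=[0,2]^{2n}\times\{2\delta\le s_j\le4\delta\},\qquad U=[-1,3]^{2n}\times\{\delta\le s_j\le5\delta\}.$$
Take $\delta$ small and $r$ large. Constants $C$ below do not depend on $\delta$ or $L$.

By (9), $\mathcal M_r(U)\le e^{C\delta N}\|f_0\|$. Where some $s_j\notin[2\delta,4\delta]$, the weighted values are at most $e^{(C-L)\delta N}\|f_0\|$. If $\|f_0\|\ge1$, then (10) at $s=\lfloor3\delta N\rfloor$ gives
$$\mathcal M_r(K')\ge e^{-C\delta N}\|f_0\|.\tag{11}$$
Fix $L>2C$. By periodicity in $u$, for every large $r$ either $\mathcal M_r(U)=\mathcal M_r(K')$ or $\mathcal M_r(U)\le e^{C\delta N}$.

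The gradient of $\Phi$ on $K'$ is bounded independently of $\delta$. So the points tested in Lemma 3 stay in a fixed compact subset of the complex torus. As $\delta\to0$, they accumulate only on solutions of (7) with $t=t^0$ and all $T_j\neq0$. By (5), any $v>V/2\pi$ satisfies the hypothesis of Lemma 3 once $\delta$ is small.

Iterate that lemma with $b$ even. We obtain
$$\limsup_r N^{-1}\log\mathcal M_r(U)\le\max(v,C\delta).$$
Use (11), then let $\delta\to0$ and $v\to V/2\pi$. This gives $\limsup N^{-1}\log\|f_0\|\le V/2\pi$. Finally, $f_0=F$ near $u_0$. ∎

## 4. Surfaces with boundary

Assume $\partial\Sigma\ne\emptyset$ and $\chi(\Sigma)<0$. Theorem B is trivial for the disc and annulus.

### 4.1 Skein algebras

Choose marked points $\mathcal P\subset\partial\Sigma$, at least two on each component, and a triangulation with these vertices in which no edge is a loop. To get one, cut $\Sigma$ into a polygon along arcs with distinct endpoints, and cone from one further marked point. Let $n$ be the number of edges, including boundary arcs.

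Let $\mathcal S$ be the Kauffman skein algebra of $\Sigma$ with variable $\sigma$. Let $\mathcal S^{\mathcal P}$ be Muller's version, which also allows arcs ending in $\mathcal P$. We take $\sigma^{1/2}=\sigma^{(r+1)/2}$, which converges in each class modulo $4$. A subscript $1$ denotes the commutative algebras with $\sigma^{1/2}$ replaced by $1$. We use the following known facts.

**(S1)** [Mu] We have $\mathcal S\subset\mathcal S^{\mathcal P}\subset\mathbb T$, where $\mathbb T$ is obtained by inverting the edges $A_1,\dots,A_n$. It has a basis $A^a$, $a\in\mathbb Z^n$, with $A^aA^b=\sigma^{\Lambda(a,b)/2}A^{a+b}$ for an integral skew form $\Lambda$. The expansion of a diagram has coefficients in $\mathbb Z[\sigma^{\pm1/2}]$, given by polynomials independent of $r$.

**(S2)** [Mu, BZ] Each interior edge $k$ has an exchange vector $b_k$, the alternating sum of the sides of its quadrilateral, with $\Lambda(e_j,b_k)=4\delta_{jk}$. Flipping $k$ produces the edge
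$$A_k'=(1+\sigma^{-2}A^{b_k})A^{\iota e_k}.$$
Here $\iota$ is an isometry from the new lattice to the old one. It fixes $e_j$ for $j\ne k$, and $\iota e_k$ has $k$-th coordinate $-1$. It identifies the spans of the exchange vectors.

**(S3)** [LP, AF] The map $A^a\mapsto A^{ra}$ embeds $\mathbb T_1$ in the center of $\mathbb T$. It sends each simple arc to its $r$-th power, and each simple closed curve $\gamma$ to the Chebyshev polynomial $T_r(\gamma)$. The algebra $\mathcal S$ is a finite module over the image of $\mathcal S_1$.

**(S4)** [FG1] A framing of $\Sigma$ embeds $\mathcal S_1^{\mathcal P}$ in the regular functions on
$$\mathcal Y=\mathrm{Hom}(\pi_1\Sigma,SL_2\mathbb C)\times(\mathbb C^2)^{\mathcal P}.$$
A simple closed curve goes to $(-1)^{\mathrm{rot}}$ times its trace, where $\mathrm{rot}$ is the rotation number. An arc goes, up to sign, to the determinant of its endpoint vectors after parallel transport. The function $-A^{b_k}$ is the cross-ratio of the four lines at the vertices of the quadrilateral, in a convention determined by the orientation of $\Sigma$.

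Let $\tau$ be evaluation at the trivial representation with pairwise independent vectors. It is nonzero on all edges. Put $\mathbb T_\tau=\mathbb T/(A_i^r-\tau(A_i))$.

Isotope $f$ to have finite order on $\partial\Sigma$. A homeomorphism fixing $\partial\Sigma$ changes the values $\tau(A_i)$ only by signs. So for sufficiently divisible $\ell$, the map $\varphi=f^\ell$ fixes both $\partial\Sigma$ and $\tau$. By (S3), $\varphi(A_i)^r$ maps to $\tau(A_i)$ in $\mathbb T_\tau$. Hence $\varphi$ induces an automorphism of $\mathbb T_\tau$.

**Lemma 5.** *The spectral radius of $\varphi$ on $\mathbb T_\tau$ is at least $s_r(\varphi)^2$.*

*Proof.* Barrett's isomorphism [Ba] multiplies each curve by $(-1)^{\mathrm{rot}+1}$ and changes the sign of the Kauffman variable. It commutes with $\varphi$ and makes $V_r(\Sigma,c)$ an $\mathcal S$-module. The usual curve operators are diagonalizable with eigenvalues $-2\cos(2\pi j/r)$. So $T_r(\gamma)$ now acts by $2(-1)^{\mathrm{rot}\,\gamma}=\tau(\gamma)$, and $\mathcal S_1$ acts through $\tau$.

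The curves of a pants decomposition have simple joint spectrum, with an orthogonal eigenbasis for the nondegenerate Hermitian form. Every submodule is spanned by basis vectors. Thus $V_r(\Sigma,c)$ is an orthogonal sum of irreducible, nondegenerate submodules $V'$. Dehn twists act as polynomials in curve operators, so $\varphi$ preserves each $V'$. Its spectrum there is invariant under $z\mapsto1/\bar z$. So its spectral radius on $\mathrm{End}(V')$ is the square of that on $V'$.

It remains to show that $J=\ker(\mathcal S\to\mathbb T_\tau)$ annihilates $V'$. Then $\mathrm{End}(V')$ is an equivariant subquotient of $\mathbb T_\tau$, and the lemma follows.

For $s\in J$, consider the characteristic polynomial of multiplication by $s$ on the free $\mathbb T_1$-module $\mathbb T$. By (S3), its coefficients are integral over $\mathcal S_1$. By (S4), $\mathcal S_1$ is the ring of invariants of the connected group $SL_2\ltimes(\mathbb C^2)^{\mathcal P}$ acting on the smooth variety $\mathcal Y$. It is therefore integrally closed in $\mathbb C(\mathcal Y)$, so the coefficients lie in $\mathcal S_1$.

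Since $s\in J$, the nonleading coefficients vanish at $\tau$. By Cayley–Hamilton, $s$ acts nilpotently on $V'$. The image of $J$ is thus a nil ideal of $\mathrm{End}(V')$, and so is zero. ∎

### 4.2 Laurent coefficients

Join the triangulation to its image under $\varphi$ by flips. Let $y_j\in\mathrm{Frac}\,\mathbb T_1$ be the function $A^{b_k}$ of the $j$-th flipped edge, taken in the triangulation where it is flipped. Put
$$\mathcal V(\varphi)=\sup\Big|\sum_jD(-y_j)\Big|,$$
over generic points of $(\mathbb C^*)^n$.

**Proposition 6.** $\displaystyle\limsup_r N^{-1}\log s_r(\varphi)\le\mathcal V(\varphi)/2\pi$.

*Proof.* Fix $r$ modulo $4$. Write $\|\cdot\|_1$ for the sum of the absolute values of the coefficients in $\mathbb T$. The $A^a$ with even entries $2r\le a_i<4r$ give a basis of $\mathbb T_\tau$, and $\varphi(A^a)$ has degree $O(r)$. By Lemma 5, it suffices to show, uniformly in these $a$, that
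$$\log\|\varphi(A^a)\|_1\le N\mathcal V(\varphi)/\pi+o(N).\tag{12}$$

*Flips as conjugations.* Put $\bar{\mathbb T}=\mathbb T/(A_i^r-1)$. For a linear form $\theta$, let $\pi_\theta:\mathbb T\to\bar{\mathbb T}$ send $A^a$ to $\zeta^{\theta(a)}\bar A^a$. For one flip, take $\alpha=\theta(b_k)+\frac14$ and $g=\psi(\sigma\bar A^{b_k})$. Then $g$ commutes with the other edges. By (S2) and the recurrence for $\psi$,
$$\pi_\theta(A_k')=\zeta^{\theta(\iota e_k)+\beta}\,g\bar A^{\iota e_k}g^{-1}.$$
Iterating gives, for $a\ge0$,
$$\pi_\theta\varphi(A^a)=\zeta^{\theta'(a)}\,g\bar A^{\iota a}g^{-1},\qquad g=\prod_j\psi_j(\sigma\bar A^{v_j}).\tag{13}$$
Now $\iota$ is the composite isometry, and $v_j$ is the transported exchange vector of the $j$-th flip.

The data $\theta',\alpha_j,\beta_j$ do not depend on $r$. They exist provided no $y_j$ equals $-1$ at $\mathbf e(2\theta)$. For real $\theta$ this excludes a closed null set, and the data can be chosen bounded on compact subsets of its complement.

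*Applying Theorem 4.* Let $\mathbb L=2\mathbb Z^n+\sum\mathbb Zb_k$. It contains every $v_j$, and $\Lambda(\mathbb L,\mathbb L)\subset4\mathbb Z$. Choose a basis of $\mathbb L$, and use it as coordinates for $l\in\mathbb L$ and, dually, for $\theta$. Let $A^{[l]}$ be the ordered monomials in this basis. They multiply up to integer powers of $\zeta$. Since $r$ is odd, those with $l\in(\mathbb Z/r)^n$ give a basis of $\bar{\mathbb T}$.

Identify $\bar{\mathbb T}$ with the functions of $k\in(\mathbb Z/r)^n$ by $\bar A^{[l]}\mapsto\zeta^{k\cdot l}$. Left and right multiplication by $\sigma\bar A^{v_j}$ become monomials $L_j$ and $R_j$. The element $g\bar A^{[l]}g^{-1}$ becomes
$$F(k,l)=\prod_j\psi_j(L_j)\psi_j(R_j)^{-1}\,\zeta^{k\cdot l}.$$

We check the hypothesis of Theorem 4 by exhibiting annihilators.

- Multiplying $\bar A^{[l]}$ on the left by $\bar A^{2\iota e_i}$ is a monomial operator in $l$. By (13), it has the same effect on $F$ as left multiplication by $\zeta^{-2\theta'(e_i)}\pi_\theta\varphi(A_i^2)$. The latter is a difference operator in $k$, because $\varphi(A_i^2)$ is a fixed Laurent polynomial with exponents in $\mathbb L$.
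- The same holds on the right.
- If the integral linear form $p$ vanishes on all exchange vectors, then $\zeta^{p\cdot l}F(k,l)=F(k+p,l)$.

By (S2), every rational linear form is the sum of some $\Lambda(w,\cdot)$ and a form vanishing on the exchange vectors. So the exponents of these monomials in $l$ span $\mathbb Q^{2n}$. On $\mathrm{Ch}(F)$, the coordinates belonging to $k$ therefore determine the others up to finitely many choices.

The commutative version of (S2) gives
$$y_j=A^{v_j}\prod_{i<j}(1+y_i)^{\Lambda(v_i,v_j)/4}.$$
Since $\sigma\to-1$, the functions $z$ attached to $L_j$ and $R_j$ are the values of $-y_j$ at two characters of $\mathbb L$. Hence $V\le2\mathcal V(\varphi)$.

*Removing the exceptional set.* We use the following form of the Remez inequality. For every $\delta>0$ there is $\eta>0$ such that a trigonometric polynomial of degree $d$ in $n$ variables, bounded by $1$ outside a set of relative measure $\eta$, is bounded everywhere by $Ce^{\delta d}$. This follows from the one-variable case [E] by Fubini's theorem.

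Call $a_*\in\mathbb R_{>0}^n$ *generic* if $\Pi(\cdot,\mathbf e(\iota a_*))$ is not identically zero. Such points are dense. Take even vectors $a_r$ with $a_r/N\to a_*$ generic, and write
$$\varphi(A^{a_r})=\sum_lc_lA^{[l]},\qquad S_r(u)=\sum_lc_l\,\mathbf e(u\cdot l).$$
By (13), $|S_r((k+\theta)/N)|\le C|F(k,\iota a_r)|$.

Let $\theta$ range over a compact set of allowed values in $[0,1]^n$, of measure close to $1$. Let $k/N$ avoid a small neighborhood of the zeros of $\Pi(\mathbf e(\cdot),\mathbf e(\iota a_*))$. Theorem 4 then bounds $\log|S_r|$ by $N\mathcal V(\varphi)/\pi+o(N)$ outside a set of arbitrarily small measure. Since $\deg S_r=O(N)$, the Remez inequality gives (12) for $a_r$.

Finally, for any $\delta>0$, finitely many such sequences suffice to write every required $a$ as $a_r+a'$ with $0\le a'_i\le\delta N$. The norm is submultiplicative and $\|\varphi(A^{a'})\|_1\le e^{C\delta N}$. Letting $\delta\to0$ proves (12). ∎

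### 4.3 Comparison with the volume

Let $R\subset M$ be a properly embedded cooriented surface. Let $\tilde M$ be the associated infinite cyclic cover, with deck transformation $t$. Let $B_\ell\subset\tilde M$ be the part between $R$ and $t^\ell R$, and let $T$ be a relative fundamental cycle of $R$.

**Lemma 7.** *There are real fundamental chains $c_\ell$ of $B_\ell$ with $\partial c_\ell=t^\ell T-T$ modulo $\partial\tilde M$ and $\|c_\ell\|_1\le\ell\|M\|+o(\ell)$.*

*Proof.* Work modulo the boundary of $M$ and $\tilde M$, and fix any $c_1$. It projects to a fundamental cycle of $M$. If $z$ is another fundamental cycle and $\tilde z$ is a lift, then $\tilde z-c_1=\partial w+(t-1)w'$ for finite chains $w,w'$. For a suitable constant $C$, the chain
$$\sum_{j=0}^{\ell-1}t^jc_1+\partial\sum_{j=C}^{\ell-C}t^jw$$
lies in $B_\ell$ and has norm at most $\ell\|z\|_1+O(1)$. Let $\|z\|_1\to\|M\|$. ∎

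**Lemma 8.** $\mathcal V(f^\ell)\le\ell\,\mathrm{Vol}(M_f)+o(\ell)$.

*Proof.* Let $C_*$ be the complex of $\pi_1\Sigma$-coinvariant alternating real chains on tuples of points of the universal cover $\tilde\Sigma$. Let $C_*'$ be spanned by tuples lying in a single boundary line. These complexes compute $H_*(\Sigma)$ and $H_*(\partial\Sigma)$, so $H_3(C_*/C_*')=0$.

An equivariant map of sets $\xi:\tilde\Sigma\to\mathbb{CP}^1$ defines a 3-cocycle $\mathrm{vol}_\xi$ by signed volumes of ideal tetrahedra. It is bounded by $v_3$. Let $T$ be the sum of the triangles. The flip tetrahedra form a chain $c$ with $\partial c=f^\ell T-T$. By (S4), at a generic point $\sum D(-y_j)=\pm\mathrm{vol}_\xi(c)$ for some representation and some $\xi$.

Choose an equivariant $\xi'$ that is constant on each boundary line, using fixed points of the boundary holonomies. The prism construction shows that $\mathrm{vol}_\xi-\mathrm{vol}_{\xi'}$ is the coboundary of a cochain bounded by $3v_3$. So the two values on $c$ differ by at most $6v_3\|T\|_1$.

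The cocycle $\mathrm{vol}_{\xi'}$ vanishes on $C'_*$. Its value on $c$ therefore equals its value on the projection to $\Sigma$ of the chain $c_\ell$ of Lemma 7. That value is at most $v_3\|c_\ell\|_1$ in modulus. ∎

Since $s_r(f)^\ell\le s_r(f^\ell)$, Proposition 6 and Lemma 8 prove Theorem B and Theorem A(a) for surfaces with boundary.

## 5. The remaining cases

Call $M$ *bad* if $LTV(M)>\mathrm{Vol}(M)$. The double $\mathcal DM$ along the boundary tori has $TV_r(\mathcal DM)=TV_r(M)^2$ and $\|\mathcal DM\|\le2\|M\|$ [DK]. So the double of a bad manifold is bad.

### 5.1 Amplification

Let $M$ be closed, and let $R\subset M$ be a cooriented surface without sphere components, with $[R]\ne0$. Form $B_\ell$ as above.

For each component $S$ of $R$, at either end of $B_\ell$, the kernel of $H_1(S;\mathbb Q)\to H_1(B_\ell;\mathbb Q)$ is isotropic and increases with $\ell$. So all these kernels lie in two proper subspaces of $H_1(S;\mathbb Q)$. Choose a pants decomposition $P$ of $R$ whose curves avoid these subspaces, with one curve on each torus component. To find one, start with nonseparating curves and use the Zariski density of $Sp_{2g}(\mathbb Z)$.

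In the double $\mathcal DB_\ell$, insert two product layers $R\times I$ at each of the two gluing surfaces. Drill out $P\times\{1/2\}$ from all four layers. Call the result $M_\ell$.

**Lemma 9.** *We have $LTV(M_\ell)\ge2\ell\,LTV(M)$ and $\|M_\ell\|\le2\ell\|M\|+o(\ell)$. The first homology of each boundary torus injects into $H_1(M_\ell;\mathbb Q)$.*

*Proof.* Let $Z\in\mathrm{End}\,V_r(R)$ be the operator of $M$ cut along $R$, so $TV_r(M)=|\mathrm{tr}\,Z|^2$. Let $e_a$ be the orthogonal basis attached to $P$, normalized by $\langle e_a,e_a\rangle=\pm1$.

The projection onto color $i$ along a curve is obtained by decorating the curve with the combination of colors $j$ having coefficients $S_{0i}S_{ij}$. Here $S$ is the real orthogonal modular matrix, so this vector of $V_r(T^2)$ has norm at most $1$.

At one end of $B_\ell$, decorate one copy of $P$ so as to project onto $e_a$. At the other end, project onto $e_b$. Color the remaining copies trivially. The resulting invariant has modulus $|\langle Z^\ell e_a,e_b\rangle|^2$. By Cauchy–Schwarz,
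$$|\langle Z^\ell e_a,e_b\rangle|^4\le TV_r(M_\ell).$$
Hence the spectral radius of $Z$ satisfies
$$\mathrm{sr}(Z)^{4\ell}\le r^C\,TV_r(M_\ell),\tag{14}$$
which gives the first claim. The second follows from Lemma 7, since the drilled layers do not depend on $\ell$.

Each drilled curve is nonzero in $H_1(\mathcal DB_\ell;\mathbb Q)$, because $B_\ell$ is a retract of its double. Its meridian is zero there, but is detected in $M_\ell$ by the annulus joining the curve to its parallel copy. This gives the last claim. ∎

**Proof of Theorem B for closed surfaces.** The sphere is trivial. Otherwise let $R$ be the fiber of $M_f$. Then $M_\ell$ is the exterior in $\Sigma\times S^1$ of horizontal curves that are nonzero in $H_1(\Sigma)$.

Choose a closed integral 1-form $\omega$ on $\Sigma$ with nonzero periods on these curves. Choose a function $h$ on $\Sigma\times S^1$ such that $\omega+dh$ is nowhere zero along them. For a large integer $K$, the form $K\,dt+\omega+dh$ defines a fibration transverse to the curves.

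So $M_\ell$ is fibered with boundary, and Section 4 gives $LTV(M_\ell)\le2\ell\,\mathrm{Vol}(M_f)+o(\ell)$. Now use (14) and let $\ell\to\infty$. This also completes Theorem A(a). ∎

### 5.2 Removing guts

We use Friedl and Kitayama's form [FK, §§3–4] of Agol's argument. Let $M$ be closed, connected and irreducible. A *decorated surface* consists of:

- an incompressible Thurston-norm-minimizing surface $R$ with $[R]\ne0$;
- a decomposition of the complementary sutured manifold along product discs and incompressible product annuli.

Its *guts* are the resulting pieces that are not products. Each gut $Q$ has nontrivial fundamental group, which injects into $\pi_1M$. It has a Gabai complexity $c(Q)$, which lies in a well-ordered set and does not depend on orientations. If there are no guts, $M$ fibers.

**Cutting proposition** [FK, §4]. *Given a decorated surface $R$ and $\phi\in H^1(M;\mathbb Z)$, there is a decorated surface in a class $\phi+m[R]$, for some integer $m$, with the following property. Each of its guts $Q'$ lies in a gut $Q$ of $R$. Either $c(Q')<c(Q)$, or $Q'$ is isotopic to $Q$ and $\phi|_Q=0$.*

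Call a gut *visible* if its first homology has nonzero image in $H_1(M;\mathbb Q)$. Cutting by a class that is nonzero on all visible guts lowers their maximal complexity. So finitely many cuts remove all visible guts. We call this *cleaning*.

**Lemma 10.** *Let $M$ be bad, with a decorated surface $R$. Then there is a bad closed connected irreducible manifold $M'$, with a decorated surface and a map $M'\to B_\ell$ for some $\ell$, with the following property. The group of each gut $Q'$ of $M'$ maps injectively into the group of a lift of a gut $Q$ of $R$. Moreover $c(Q')\le c(Q)$, and in case of equality this map is an isomorphism.*

*Proof.* The double $\mathcal DM_\ell$ is irreducible, because all the gluing surfaces are incompressible and all the drilled curves are essential. Folding and filling give a map $\mathcal DM_\ell\to B_\ell$.

Take all the copies of $R$ bounding its layers, cooriented cyclically around each copy of $M_\ell$. The complementary pieces are copies of $M$ cut along $R$, and doubled drilled products. The first are taut. So are the second, because drilling does not decrease the Thurston norm and the norm is additive across incompressible tori. Hence this surface is norm-minimizing [G].

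Decorate the first kind of piece as before. Decorate the second by vertical annuli on both sides of each drilled curve. The guts are then copies of the old guts, together with neighborhoods $T^2\times I$ of the boundary tori of $M_\ell$. By Lemma 9, the groups of the latter inject into rational homology. So after cleaning, no gut lies in them.

It remains to choose a component. By Lemma 9, $LTV(M_\ell)-\mathrm{Vol}(M_\ell)\to\infty$. For large $\ell$, the components of $B_\ell$ that do not meet both ends form a fixed finite list. They contribute a bounded amount to this difference. So some component of $\mathcal DM_\ell$ is bad and comes from a component meeting both ends. On it the surface has nonzero class. Take that component and clean. ∎

Call a subgroup of a group $\Gamma$ *reachable* if it ends a finite chain
$$\Gamma=\Gamma_0\ge\dots\ge\Gamma_k,\qquad \Gamma_{i+1}=\phi_i^{-1}(p_i\mathbb Z),\quad \phi_i:\Gamma_i\to\mathbb Z,\quad p_i\ge1.$$
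Preimages, conjugates and finite intersections of reachable subgroups are reachable. Let $\Gamma^\infty$ be the intersection of all reachable subgroups. Every homomorphism $\Gamma\to\Gamma'$ sends $\Gamma^\infty$ into $\Gamma'^\infty$. A finitely generated RFRS group has $\Gamma^\infty=1$.

Call a decorated surface *separable* if each gut group meets $(\pi_1M)^\infty$ trivially. Cutting and Lemma 10 both preserve this property.

**Proposition 11.** *A manifold with a separable decorated surface is not bad.*

*Proof.* Suppose there is a bad example. It has guts, by Theorem A(a). Choose one whose maximal gut complexity $c$ is least. By separability, there is a chain in $\Gamma=\pi_1M$ as above whose last term $\Gamma_k$ is normal and contains no gut group.

We construct bad separable examples $M^{(i)}$ with homomorphisms $\theta_i:\pi_1M^{(i)}\to\Gamma_i$ such that:

- all guts have complexity at most $c$;
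- each gut of complexity $c$ has image conjugate in $\Gamma$ to an original gut group.

Start with $M^{(0)}=M$. Given $M^{(i)}$, replace its surface by $p_i$ parallel copies, which does not change the guts. Cut by the class $\phi_i\theta_i$. The new surface has class congruent to $\phi_i\theta_i$ modulo $p_i$.

Now apply Lemma 10 to obtain $M^{(i+1)}$. Its map to $M^{(i)}$ factors through the infinite cyclic cover of that class. So composing with $\theta_i$ gives a homomorphism into $\Gamma_{i+1}$, and both conditions persist.

At $i=k$, no gut can have complexity $c$. This contradicts minimality. ∎

### 5.3 Proof of Theorem A(b) and (c)

**(c)** Pass to prime summands. The cases $S^3$, $S^1\times S^2$ and the solid torus are trivial. So assume $M$ is irreducible, with incompressible boundary and nontrivial RFRS group. Then $b_1(M)>0$. If $M$ is closed, every decorated surface is separable, and Proposition 11 applies.

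Otherwise choose a class that is nonzero on every boundary torus. Represent it by an incompressible norm-minimizing surface $R$ with coherently oriented boundary. Decorate $\mathcal DR\subset\mathcal DM$ by the annuli $\partial M\setminus\partial R$. Each gut lies in one copy of $M$, so the retraction $\mathcal DM\to M$ shows that the surface is separable. Hence neither $\mathcal DM$ nor $M$ is bad.

**(b)** We may assume that the Seifert surface $R$ is not a disc. Its complement $H$ is a handlebody and a rational homology product. So $R$ is norm-minimizing and incompressible, and $M$ is irreducible. Choose a prime $p$ not dividing the determinant of the Seifert matrix.

We claim that each copy of $H$ in $B_\ell$ satisfies $\pi_1H\cap(\pi_1B_\ell)^\infty=1$. By excision, $H_*(B_\ell,H;\mathbb F_p)=0$. This persists in every tower of regular $\mathbb Z/p$-covers $(B',H')$, since $\mathbb F_p[\mathbb Z/p]$ has a filtration with trivial quotients.

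It follows that $H_1(B';\mathbb Z_{(p)})\cong H_1(H';\mathbb Z_{(p)})$, which is free. Every map $\pi_1H'\to\mathbb Z/p$ is therefore the restriction of an integral class on $B'$, reduced modulo $p$. Free groups are residually finite $p$-groups, so the claim follows.

Suppose $M$ is bad. Decorate $\mathcal DR\subset\mathcal DM$ as in (c), and apply Lemma 10. Compose the resulting map with the fold onto the block $B_\ell$ of $M$. Each gut group then injects into a copy of $\pi_1H$. By the claim, we have a bad manifold with a separable decorated surface, contradicting Proposition 11. ∎
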